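\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Multipole vortex patch equilibria without non-degeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every stationary or uniformly translating configuration of finitely many point vortices in the plane is the limit of a family of vortex patch equilibria of the Euler equations, with exactly one strictly convex patch for each vortex. For these motions this removes the non-degeneracy hypothesis from a theorem of Hassainia and Wheeler; the configuration need not even be isolated. The proof rests on a Wronskian identity for the linearized point vortex system. We obtain the same result for all collinear rotating configurations. Every other rotating configuration of $N$ vortices can be desingularized if one adds $4N+2$ convex satellite patches, which collapse onto one of the vortices and whose circulations tend to zero.
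\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical discussion}
We consider the incompressible Euler equations in the plane $\R^2\simeq\C$,
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad
\overline{u(x)}=\frac1{2\pi i}\int_\C\frac{\omega(y)}{x-y}\,dA(y).
\end{equation}
This is the case $\alpha=0$ of the generalized surface quasi-geostrophic (gSQG) equations. A \emph{vortex patch equilibrium} is a solution which moves rigidly and whose vorticity is a linear combination of characteristic functions of bounded domains. When the domains are small they should lie near an equilibrium of point vortices. Our concern is the converse: which point vortex equilibria are limits of patch equilibria?

Early results on this question include those of Turkington \cite{T} for regular polygons and of Wan \cite{Wan} for more general rotating systems. Hmidi and Mateu \cite{HM} constructed symmetric pairs by applying the implicit function theorem to the contour equations. Their method was extended to asymmetric pairs in \cite{HH}, and their branches were continued globally in \cite{GH}. The general theorem is due to Hassainia and Wheeler \cite{HW}. For $\alpha\in[0,1)$, they desingularize every rotating, translating or stationary equilibrium which is \emph{non-degenerate}, allowing the positions and circulations to vary along the family. Cuba \cite{Cuba} has extended this to $\alpha\in[1,2)$, and Chen, Walsh and Wheeler \cite{CWW} have proved a counterpart for hollow vortices. Both keep the non-degeneracy hypothesis. In bounded domains, one similarly starts from a critical point of the Kirchhoff--Routh function which is non-degenerate \cite{LWZ} or stable under $C^1$ perturbations \cite{CLW}.

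Such hypotheses have to be checked for each configuration, and they can fail; see Section~\ref{sec:examples}. For fixed circulations there are even continua of equilibria of arbitrarily large dimension, given by roots of Adler--Moser polynomials \cite{Aref,Cl}. The counting and finiteness theorems for generic circulations \cite{ON,Xue} leave out such exceptional cases. In this paper we desingularize equilibria of \eqref{euler} with no assumption of non-degeneracy, stability or genericity.

\subsection{Statement of the general results}
Fix $\Omega,U\in\R$ with $\Omega U=0$. For $N\ge2$, let $\mathcal C_N$ be the set of $\lambda=(z,\gamma)\in\C^N\times\R^N$ with distinct $z_j$ and nonzero $\gamma_j$. Point vortices at $z_j$ with circulations $\pi\gamma_j$ move with the rigid velocity field $iU+i\Omega x$ if and only if
\begin{equation}\label{P}
P_j(\lambda):=\sum_{k\ne j}\frac{\gamma_k}{z_j-z_k}-2U-2\Omega\overline{z_j}=0,\qquad j=1,\dots,N.
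\end{equation}
A solution is \emph{rotating} if $\Omega\neq0$, \emph{translating} if $U\ne0$, and \emph{stationary} otherwise. With $\Gamma=\sum_j\gamma_j$ and $L=\sum_{j<k}\gamma_j\gamma_k$, one has the classical identities
\begin{equation}\label{ident}
\sum_j\gamma_jP_j=-2U\Gamma-2\Omega\sum_j\gamma_j\overline{z_j},\qquad
\sum_j\gamma_jz_jP_j=L-2U\sum_j\gamma_jz_j-2\Omega\sum_j\gamma_j|z_j|^2 .
\end{equation}
Consider the real Jacobian of $P$ at a solution, taken with respect to $z$, $\gamma$ and the nonzero velocity, if there is one. By \eqref{ident} its rank is at most $2N-1$, and at most $2N-3$ in the stationary case. The non-degeneracy required in \cite{HW} is that this bound be attained.

Given $b_j>0$ and a small $\eps>0$, we look for vorticities
\begin{equation}\label{ansatz}
\omega^\eps=\sum_j\frac{\pi\gamma_j}{|\cD_j|}\chi_{\cD_j},\qquad \cD_j=z_j+\eps b_j\cO_j,
\end{equation}
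where the $\cD_j$ have disjoint closures and the exterior of $\cO_j$ is the image of $\{|w|>1\}$ under a conformal map $\phi_j(w)=w+f_j(w)$. The functions $f_j$ belong to the Banach space
\[
\mathcal V:=\Big\{f(w)=\sum_{n\ge1}a_nw^{-n}:\ a_n\in\C,\ \ \|f\|_{\mathcal V}:=\sum_{n\ge1}n2^{n+1}|a_n|<\infty\Big\}.
\]

\begin{theorem}\label{thm:main}
Let $\lambda^*=(z^*,\gamma^*)\in\mathcal C_N$ be any solution of \eqref{P} which is stationary, or translating, or rotating and collinear. Let $b_1,\dots,b_N>0$. Then there are $\eps_1>0$, an integer $p\ge1$ and a curve $(f,\lambda)\colon[0,\eps_1)\to\mathcal V^N\times\mathcal C_N$, real analytic in $\eps^{1/p}$ and starting at $(0,\lambda^*)$, with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item For $0<\eps<\eps_1$, the vorticity \eqref{ansatz} generates a vortex patch equilibrium with the same velocities $\Omega,U$.
\item The $N$ patches are strictly convex, with real analytic boundaries, and
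\[
\phi_j(w)=w+\eps^2b_j^2\sum_{k\ne j}\frac{\gamma_k^*}{\gamma_j^*}\,\frac{\overline w}{(\overline{z_j^*}-\overline{z_k^*})^2}+o(\eps^2),\qquad |w|=1.
\]
\end{enumerate}
\end{theorem}

Our second theorem covers all the remaining equilibria, at the price of some additional patches which disappear in the limit.

\begin{theorem}\label{thm:rot}
Let $\lambda^*\in\mathcal C_N$ be any rotating solution of \eqref{P}. Set $N'=5N+2$ and let $b_1,\dots,b_{N'}>0$. Then there is a smooth curve $(f,\lambda)\colon(0,\eps_1)\to\mathcal V^{N'}\times\mathcal C_{N'}$ along which \eqref{ansatz} generates an equilibrium with angular velocity $\Omega$, made of $N'$ strictly convex patches with real analytic boundaries. As $\eps\to0$ we have $f\to0$ and
\begin{equation}\label{limit}
(z_j,\gamma_j)\to(z_j^*,\gamma_j^*)\quad\text{for }j\le N,\qquad (z_j,\gamma_j)\to(z_1^*,0)\quad\text{for }j>N.
\end{equation}
\end{theorem}

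Thus for \emph{every} solution of \eqref{P} there are equilibria $\omega^\eps$, made of a fixed number of disjoint convex patches, such that $\omega^\eps\rightharpoonup\pi\sum\gamma_j^*\delta_{z_j^*}$ and $|\omega^\eps|\rightharpoonup\pi\sum|\gamma_j^*|\delta_{z_j^*}$, and whose supports shrink to the vortices.

\begin{remark}
As in \cite{HW}, the circulations depend on $\eps$ and the ratios of the sizes are prescribed. The vorticity of the $j$-th patch is written there as $\gamma_j/(\eps b_j)^2$, which in Theorem~\ref{thm:main} amounts to multiplying $\gamma_j$ by $1+O(\eps^4)$. We make no claim of uniqueness.
\end{remark}

\begin{remark}
Two questions are not settled here. We do not know whether the satellites in Theorem~\ref{thm:rot} can always be omitted. We also do not treat the gSQG equations with $\alpha>0$, since our arguments use the holomorphy of the Euler kernel.
\end{remark}

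\subsection{Applications}
Theorem~\ref{thm:main} applies to every member of the Adler--Moser families, with no rank to compute. It also applies to the stationary configuration of seven vortices
\begin{equation}\label{seven}
\begin{array}{c|cccc}
z_j&0&\pm1&\pm\sqrt{15}&\pm i\sqrt6\\ \hline
\gamma_j&21&-38&58&22
\end{array}
\end{equation}
Theorem~\ref{thm:rot} applies to the two rotating squares
\begin{equation}\label{squares}
\gamma=1\ \text{ at }\ i^k,\qquad \gamma=s\ \text{ at }\ \sqrt s\,e^{i\pi/4}i^k\qquad(0\le k\le3),\qquad s+s^{-1}=\tfrac83,\quad\Omega=\tfrac32 .
\end{equation}
We shall check that both \eqref{seven} and \eqref{squares} are degenerate. The proof of Theorem~\ref{thm:rot} also shows that every rotating point vortex equilibrium is a limit, in the sense of \eqref{limit}, of non-degenerate ones (Proposition~\ref{prop:dense}).

\subsection{Idea of the proof}
A Lyapunov--Schmidt reduction turns the patch problem into an equation $P^\eps(\lambda)=0$, where $P^\eps$ is an analytic perturbation of $P$. Suppose that $\Omega=0$. The equilibria with circulations $\gamma^*$ then form, modulo symmetries, a complex algebraic set $X$. The points which are limits of zeros of $P^\eps$ form a closed set, so it is enough to treat generic points of $X$.

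Transversally to $X$ the equations are holomorphic with an isolated zero, and so they have positive degree. The equations along $X$ must be solved by varying the circulations, which are only real parameters. This is possible wherever the values of the regularized stream function at the vortices define a real immersion of $X$. We prove that they do so generically. The main ingredient is a Wronskian identity, which yields an estimate on the kernel of $D_zP$ that is uniform up to collisions.

When $\Omega\ne0$ the system is not holomorphic. We then surround one vortex by two weak regular polygons, and show that the first multipole moments of the resulting cluster can be adjusted freely. This allows the cluster to exert arbitrary small forces on the other vortices, which removes the degeneracy.

\subsection{Notation}
We write $\T$ for the unit circle, $\one=(1,\dots,1)$, and $Z_\reg$ for the set of smooth points of an algebraic set $Z$. If $F$ is meromorphic, $F_{j,n}$ denotes the coefficient of $(x-z_j)^n$ in its Laurent series at the $j$-th vortex.

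\subsection{Outline of the paper}
Section~\ref{sec:reduction} contains the reduction to finite dimensions. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, the examples are verified in Section~\ref{sec:examples}, and Theorem~\ref{thm:rot} is proved in Section~\ref{sec:rot}.

\section{Reduction of the vortex patch equations}\label{sec:reduction}
This section adapts the approach of \cite{HM,HW}; see also \cite{LWZ}. We give the details because we need analytic dependence on $\eps$.

\subsection{Boundary equations}
Let $\mathcal A$ be the Banach algebra of functions $\sum c_nw^n$ on $\T$ with norm $\sum2^{|n|}|c_n|$, and $\mathcal A_2$ the algebra of functions $\sum c_{kn}\tau^kw^n$ on $\T^2$ with norm $\sum2^{|k|+|n|}|c_{kn}|$. For $f\in\mathcal V$ and $\phi(w)=w+f(w)$, the quotient
\[
q(\tau,w):=\frac{\phi(\tau)-\phi(w)}{\tau-w}=1-\sum_{n\ge1}a_n\sum_{k=1}^n\tau^{-k}w^{k-n-1}
\]
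satisfies $\|q-1\|_{\mathcal A_2}=\|f'\|_{\mathcal A}=\|f\|_{\mathcal V}$. Hence, if $\|f\|_{\mathcal V}<1$, then $\phi$ maps $\{|w|\ge1\}$ injectively onto the complement of a bounded domain $\cO$ with analytic boundary and area $\pi(1-\sum n|a_n|^2)$. If $\|f\|_{\mathcal V}$ is small, then $\Re(1+w\phi''/\phi')>0$ on $\T$ and $\cO$ is strictly convex.

Let $\tilde u=u-iU-i\Omega x$ be the relative velocity associated with \eqref{ansatz}. It is continuous and divergence free, and
\begin{equation}\label{V}
V(x):=2i\,\overline{\tilde u(x)}=\sum_k\frac{\gamma_k}{|\cD_k|}\int_{\cD_k}\frac{dA(y)}{x-y}-2U-2\Omega\overline x .
\end{equation}
The patches form an equilibrium if and only if $\tilde u\cdot\vec n=0$ on each $\partial\cD_j$. At the point $x=z_j+\eps b_j\phi_j(w)$, $w=e^{i\theta}$, we have
\begin{equation}\label{flux}
\tilde u\cdot\vec n\,ds=\tfrac12\cG_j(w)\,d\theta,\qquad \cG_j(w):=\Im\big\{\eps b_jV(x)\,w\phi_j'(w)\big\}.
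\end{equation}
By Green's formula, $\int_{\cO}(x-y)^{-1}dA(y)=\frac1{2i}\int_{\partial\cO}\frac{\overline y-\overline x}{x-y}\,dy$. Therefore
\begin{equation}\label{G}
\cG_j(\eps,f;\lambda)=\Im\Big\{\Big(\gamma_j\,\mathcal I[f_j]+\eps b_jw\,\mathcal E_j(z_j+\eps b_j\phi_j)\Big)\phi_j'\Big\},
\end{equation}
where
\begin{align*}
\mathcal I[f](w)&:=\frac1{2i|\cO|}\int_\T\frac{\overline{q(\tau,w)}}{q(\tau,w)}\,\phi'(\tau)\,\frac{d\tau}\tau,\\
\mathcal E_j(x)&:=\sum_{k\ne j}\frac{\gamma_k}{2i|\cO_k|}\int_\T\frac{\overline{\phi_k(\tau)}\,\phi_k'(\tau)\,d\tau}{x-z_k-\eps b_k\phi_k(\tau)}-2U-2\Omega\overline x .
\end{align*}
These expressions make sense for small $\eps$ of either sign.

\subsection{Regularity and linearization}
Formula \eqref{G} involves only bounded real-linear maps, products, and inverses of invertible elements in $\mathcal A$ and $\mathcal A_2$. So $\cG_j$ is real analytic, with values in $\mathcal A$, near every point $(0,0;\lambda)$ with $\lambda\in\mathcal C_N$. The functions $q-1$, $\overline q-1$ and $f'(\tau)$ have zero mean in $\tau$, and so $\mathcal I[f]=1+O(\|f\|^2)$. It follows that
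\begin{align*}
\cG_j(0,f;\lambda)&=\gamma_j\Im f_j'+O(\|f\|^2),\\
\cG_j(\eps,0;\lambda)&=\eps b_j\Im\{P_j(\lambda)w\}-\eps^2b_j^2\sum_{k\ne j}\Im\frac{\gamma_kw^2}{(z_j-z_k)^2}+O(\eps^3).
\end{align*}
Let $\Pi$ be the projection onto the Fourier modes $|n|\ge2$. The map $f\mapsto\Im f'$ is an isomorphism from $\mathcal V$ onto the real functions in $\Pi\mathcal A$. By the analytic implicit function theorem, the system $\Pi\cG_j=0$, $1\le j\le N$, has a locally unique analytic solution $f(\eps,\lambda)$ on a neighborhood of $\{0\}\times\mathcal C_N$, and
\begin{equation}\label{fexp}
f_j(\eps,\lambda)=\eps^2b_j^2\sum_{k\ne j}\frac{\gamma_k}{\gamma_j}\frac{\overline w}{(\overline{z_j}-\overline{z_k})^2}+O(\eps^3).
\end{equation}
With this choice of $f$ we define the reduced map
\[
P_j^\eps(\lambda):=\frac1{|\cO_j|}\int_{\cO_j}\mathcal E_j(z_j+\eps b_jy)\,dA(y).
\]
Writing it as a boundary integral, we see that it is real analytic in $(\eps,\lambda)$. Moreover $P^0=P$.

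\subsection{Integral identities for the reduced map}
\begin{proposition}\label{prop:red}
Locally uniformly in $\lambda\in\mathcal C_N$, the following hold for small $\eps\geq0$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\eps>0$ and $P^\eps(\lambda)=0$, then \eqref{ansatz} generates a vortex patch equilibrium.
\item If $\Omega=0$, then $\sum_j\gamma_jP_j^\eps=-2U\Gamma$.
\item If $U=0$, then $|\Im\sum_j\gamma_jz_jP_j^\eps|\le C\eps|P^\eps|$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{ident} we may assume that $\eps>0$. The kernel in \eqref{V} is odd, so $P_j^\eps$ is the mean value of $V$ on $\cD_j$, and (ii) follows for the same reason.

The flux of $\tilde u$ through $\partial\cD_j$ vanishes and $\Pi\cG_j=0$. Hence $\cG_j=\Im\{c_jw\}$ for some $c_j\in\C$. The divergence theorem and \eqref{flux} give
\[
|\cD_j|P_j^\eps=2i\int_{\partial\cD_j}\overline{(x-z_j)}\,\tilde u\cdot\vec n\,ds=\pi\eps b_j\big(c_j-\overline{a_1c_j}\big),
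\]
where $a_1$ is the first coefficient of $f_j$. As $|a_1|<1/4$, we get $|c_j|\le C\eps|P_j^\eps|$, which proves (i). In the same way,
\[
\frac1{|\cD_j|}\Im\int_{\cD_j}(x-z_j)V\,dA=\frac1{|\cD_j|}\int_{\partial\cD_j}|x-z_j|^2\,\tilde u\cdot\vec n\,ds=O(|c_j|).
\]
If $U=0$, then $\int\omega^\eps xV\,dA$ is real, because $\frac x{x-y}+\frac y{y-x}=1$. Multiplying the last display by $\gamma_j$ and summing gives (iii).
\end{proof}

\section{Desingularization with one patch for each vortex}\label{sec:main}
Until the proof of Theorem~\ref{thm:main} at the end of this section, we assume that $\Omega=0$.

\subsection{A Wronskian identity}
Let $(z,\gamma)$ solve \eqref{P}. For $v\in\C^N$, set
\[
W(x):=\sum_k\frac{\gamma_k}{x-z_k}-2U,\qquad \Phi(x):=\sum_k\frac{\gamma_kv_k}{x-z_k},\qquad
\xi_j(z,v):=-\Phi_{j,0}=-\sum_{k\ne j}\frac{\gamma_kv_k}{z_j-z_k}.
\]
Equation \eqref{P} says that $W_{j,0}=0$ for all $j$. Thus $W^2$ has no residues, and we have the well-known formula
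\begin{equation}\label{W2}
W^2=4U^2+\sum_k\frac{\gamma_k^2}{(x-z_k)^2}.
\end{equation}
Differentiating \eqref{P} gives $(D_zP\,v)_j=v_jW_{j,1}-\Phi_{j,1}$ and
\begin{equation}\label{adjoint}
\sum_j\gamma_jv_j\,dP_j=\sum_j\gamma_j(v_jW_{j,1}-\Phi_{j,1})\,dz_j+\sum_j\xi_j\,d\gamma_j .
\end{equation}
Multiplying Laurent series, we find that near $z_j$
\begin{equation}\label{local}
\Phi W'-W\Phi'=\frac{\gamma_j\xi_j}{(x-z_j)^2}+\frac{2\gamma_j(v_jW_{j,1}-\Phi_{j,1})}{x-z_j}+O(1).
\end{equation}
The left hand side is rational and vanishes at infinity. Consequently,
\begin{equation}\label{wronski}
\Big(\frac\Phi W\Big)'=-\frac1{W^2}\sum_k\frac{\gamma_k\xi_k}{(x-z_k)^2}\qquad\text{whenever }D_zP\,v=0 .
\end{equation}

\begin{lemma}\label{lem:lip}
There is a constant $C$, depending only on $N$ and $\gamma$, such that if $P(z,\gamma)=0$ and $D_zP(z,\gamma)v=0$, then
\[
|v_j-v_k|\le C\,|\xi(z,v)|\,|z_j-z_k|\qquad\text{for all }j,k .
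\]
\end{lemma}

\begin{proof}
The function $\Phi/W$ is regular at $z_j$, with value $v_j$. We shall integrate \eqref{wronski} along a suitable path. Fix $j$ and place the origin at $z_j$. Factor $W=c\prod(x-\zeta)^{\pm1}$, where the product runs over the zeros and poles of $W$ and has at most $2N$ factors. Put
\[
M(r):=|c|\prod\max(r,|\zeta|)^{\pm1}.
\]
Call a point $x\ne0$ \emph{good} if $|x-\zeta|\ge\max(|x|,|\zeta|)/(32N)$ for every zero or pole $\zeta$. At good points, $C^{-1}M(|x|)\le|W(x)|\le CM(|x|)$.

Every interval $[r,2r]$ contains a number $r'$ at distance at least $r/(8N)$ from all the $|\zeta|$. The circle $|x|=r'$ consists of good points, and $M(r')\le2^NM(r)$. Since the circulations are real, \eqref{W2} gives
\[
\gamma_j^2\le\sum_{|z_l|<r'}\gamma_l^2=\frac1{2\pi i}\int_{|x|=r'}xW^2\,dx\le Cr^2M(r)^2 .
\]
Hence $|W(x)|\ge1/(C|x|)$ at all good points. At these points we also have $|x-z_l|\ge|x|/(32N)$ for all $l$, and so $|(\Phi/W)'|\le C|\xi|$ by \eqref{wronski}.

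Every sector with vertex $z_j$ and opening $\pi/6$ contains a ray making an angle at least $1/(10N)$ with each nonzero $\zeta$. Such a ray consists of good points. The same holds with $z_k$ in place of $z_j$. Choose such rays from $z_j$ and $z_k$, on the same side of the segment $[z_j,z_k]$ and making interior angles in $[\pi/6,\pi/3]$ with it. They meet at distance at most $|z_j-z_k|$ from both vertices. Integrating $(\Phi/W)'$ along them proves the lemma.
\end{proof}

\subsection{The variety of equilibria}
Fix a solution $(z^*,\gamma^*)$. In this subsection $\gamma=\gamma^*$. Define
\[
\begin{array}{llll}
n:=N-1,&\mathbf e(z):=\one,&\nu:=-2U\one&\text{in the translating case},\\[2pt]
n:=N-2,&\mathbf e(z):=z,&\nu:=(\Gamma-\gamma_j)_{j}&\text{in the stationary case}.
\end{array}
\]
There is no stationary pair, so $n\ge1$. The vector $\nu$ is real and nonzero. At every solution $z$ of \eqref{P} we have
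\begin{equation}\label{trivial}
D_zP\,\one=0,\qquad D_zP\,z=-2U\one,\qquad D_zP\,\mathbf e(z)=0,\qquad \xi(z,\mathbf e(z))=\nu .
\end{equation}
We remove the symmetries by freezing $z_j=z_j^*$ for $j>n$, and we identify $\C^n$ with the vectors $v\in\C^N$ such that $v_j=0$ for $j>n$. The sets
\[
X:=\{z: P(z,\gamma^*)=0,\ z_j=z_j^*\text{ for }j>n\},\qquad
\mathcal K:=\{(z,v)\in X\times\C^n: D_zP(z,\gamma^*)v=0\}
\]
are quasi-affine complex algebraic sets. Let $\Xi\colon\mathcal K\to\C^N/\C\nu$ be the map induced by $\xi$.

\begin{lemma}\label{lem:finite}
The linear maps $\Xi(z,\cdot)$ are injective, and every nonzero element of $\C^N/\C\nu$ has finitely many preimages in $\mathcal K$.
\end{lemma}

\begin{proof}
First observe that if $(z,v)\in\mathcal K$ and $v=az+b\one$, then $v=0$. In the stationary case this follows from $v_{N-1}=v_N=0$. In the translating case $a=0$ by \eqref{trivial}, and then $b=v_N=0$. Similarly, if $z$ and $az+b\one$ both lie in $X$, then $a=1$ and $b=0$.

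Fix $\xi^0\in\C^N$ and let $Y$ be an irreducible component of the fibre of $\Xi$ over its class. There is a regular function $t$ on $Y$ such that $\tilde v:=v+t\mathbf e(z)$ satisfies $\xi(z,\tilde v)=\xi^0$. By Lemma~\ref{lem:lip}, the regular functions
\[
o_{jk}:=\frac{\tilde v_j-\tilde v_k}{z_j-z_k}
\]
are bounded on $Y$ by $C|\xi^0|$. A nonconstant regular function on an irreducible variety omits only finitely many values, so each $o_{jk}$ is constant on $Y$. If these constants are all equal, then $v=0$ by our first observation, and so $\xi^0\in\C\nu$. This case occurs when $\xi^0=0$, which proves injectivity.

Suppose now that $\xi^0\notin\C\nu$. Then there are distinct indices $j,k,l$ with $o_{jk}\ne o_{jl}$. For any three distinct indices we have the identity
\[
(o_{jk}-o_{kl})(z_j-z_k)=(o_{jl}-o_{kl})(z_j-z_l).
\]
So the ratio $(z_j-z_l)/(z_j-z_k)$ is constant on $Y$, unless the three quotients attached to the triangle $jkl$ coincide. This fixes the shape of our chosen triangle. For any further index $r$, the quotients cannot coincide on both triangles $jkr$ and $jlr$, as this would give $o_{jk}=o_{jr}=o_{jl}$. Thus $z$ is determined up to a map $z\mapsto az+b\one$, and hence uniquely. By injectivity, $Y$ is a single point.
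\end{proof}

Consider now the real analytic map $\Lambda$, with values in $\R^N/\R\nu$, whose components are
\[
\Lambda_j(z):=\sum_{k\ne j}\gamma_k\log|z_j-z_k|-2U\Re z_j .
\]
By \eqref{P}, we have $d\Lambda(z)v=\Re\Xi(z,v)$ on $\mathcal K$. The next statement is of the same kind as the results on the dimension of amoebas in \cite{NS,DRY}. Its proof uses contact loci, as in Zak's theorem on tangencies \cite{Zak}.

\begin{proposition}\label{prop:imm}
Let $Z\subset X$ be a closed irreducible subvariety. Then the restriction of $\Lambda$ to $Z_\reg$ is an immersion on a dense open subset.
\end{proposition}

\begin{proof}
We use induction on $d=\dim_\C Z$, the case $d=0$ being trivial. Since $Z_\reg$ is connected and $\Lambda$ is analytic, it suffices to show that the maximal rank $r$ of the restriction equals $2d$. Suppose that $r<2d$, and let $z^0$ be a point where the rank is $r$. Let $E\subset\C^N/\C\nu$ be the complexification of $d\Lambda(T_{z^0}Z)$, so that $\dim_\C E=r$. The set
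\[
Y:=\{z\in Z_\reg:\ \Xi(z,T_zZ)\subset E\}
\]
is Zariski closed in $Z_\reg$. As $\Xi(z,T_zZ)$ is a complex subspace, $z$ lies in $Y$ if and only if $d\Lambda(T_zZ)\subset d\Lambda(T_{z^0}Z)$. In particular $z^0\in Y$.

By the constant rank theorem, $\Lambda$ maps a neighborhood $\mathcal N$ of $z^0$ in $Z_\reg$ submersively onto an $r$-dimensional submanifold. On $\mathcal N$, the space $d\Lambda(T_zZ)$ therefore depends only on $\Lambda(z)$. Hence $Y\cap\mathcal N$ is a union of fibres of $\Lambda|_{\mathcal N}$, which are real manifolds of dimension $2d-r>0$.

Let $Y'$ be an irreducible component of $Y$ through $z^0$. The points of $Y'_\reg\cap\mathcal N$ which lie on no other component form a nonempty open subset of $Y'$. The fibre through such a point is locally contained in $Y'$, so $\Lambda|_{Y'}$ is not an immersion there. The induction hypothesis, applied to the closure of $Y'$, excludes $\dim Y'<d$. Thus $Y=Z_\reg$.

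It follows that $\Xi$ maps the nonzero tangent vectors of $Z_\reg$, which form a variety of dimension $2d$, into $E$. This map has finite fibres by Lemma~\ref{lem:finite}. So $2d\le r$, a contradiction.
\end{proof}

\subsection{Existence of vortex patch equilibria}
We shall use two classical facts from analytic geometry.
\begin{enumerate}[label=(\Alph*)]
\item\label{thom} \emph{Thom's condition} \cite{HL,Hir}. Let $H$ be a nonconstant holomorphic function. Each level set of $H$ has locally a finite partition into locally closed complex submanifolds with the following property. If points $x_k$ outside the level set converge to a point $x$ of the piece $S$, and the hyperplanes $\ker dH(x_k)$ converge, then their limit contains $T_xS$.
\item\label{curve} \emph{Curve selection} \cite{Loj}. If $x$ lies in the closure of a semianalytic set $\mathcal Z$, there is a real analytic curve $c$ with $c(0)=x$ and $c(t)\in\mathcal Z$ for small $t>0$.
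\end{enumerate}
By approximation, \ref{thom} also holds when the $x_k$ are regular points of $H$ on the level set.

\begin{proposition}\label{prop:closure}
If $\Omega=0$ and $P(\lambda^*)=0$, then $(0,\lambda^*)$ lies in the closure of
\[
\mathcal Z:=\{(\eps,\lambda):\ \eps>0,\ P^\eps(\lambda)=0\}.
\]
\end{proposition}

\begin{proof}
It is enough to prove that $(0,z^0,\gamma^*)\in\overline{\mathcal Z}$ for a dense set of $z^0\in X$. We keep $z_j=z_j^*$ for $j>n$, but now let $\gamma$ vary in $\R^N$.

\smallskip
\emph{Step 1: the independent equations.} Set
\[
\Theta^\eps:=(\gamma_1P_1^\eps,\dots,\gamma_nP_n^\eps,\ell^\eps)\in\C^n\times\R,\qquad \ell^\eps:=\Re\sum_{j=1}^N\gamma_j\mathbf e_j(z)P_j^\eps .
\]
We claim that for small $\eps\ge0$, the equation $\Theta^\eps=0$ implies $P^\eps=0$. In the translating case, Proposition~\ref{prop:red}(ii) gives $\sum\gamma_jP_j^\eps=\ell^\eps=0$, and so $P_N^\eps=0$. In the stationary case it gives $\gamma_{N-1}P^\eps_{N-1}=-\gamma_NP^\eps_N=:c$. The number $(z_{N-1}-z_N)c$ has real part $\ell^\eps=0$, and its imaginary part is $O(\eps|c|)$ by Proposition~\ref{prop:red}(iii). Hence $c=0$.

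By \eqref{ident}, $\ell^0$ equals $-2U\Gamma$ in the translating case and $L$ in the stationary case. It depends only on $\gamma$, vanishes at $\gamma^*$, and has gradient $\nu$ there. When $\gamma=\gamma^*$, the first $n$ components of $\Theta^0$ form the differential of the locally defined holomorphic function
\[
H(z_1,\dots,z_n):=\sum_{j<k}\gamma_j^*\gamma_k^*\log(z_j-z_k)-2U\sum_j\gamma_j^*z_j .
\]
Thus $X$ is the critical set of $H$. From now on we regard these $n$ components as a linear form on $\C^n$.

\smallskip
\emph{Step 2: choice of $z^0$.} The function $H$ is nonconstant, and it is locally constant on $X_\reg$. Near each point of a dense open subset of $X_\reg$, the set $X$ lies in a single piece of a partition as in \ref{thom}. Together with Proposition~\ref{prop:imm}, this gives a dense set of points $z^0\in X_\reg$ such that, with $T:=T_{z^0}X$,
\begin{gather}
\Re\Xi(z^0,v)\ne0\qquad\text{for all }v\in T\setminus\{0\},\label{gen1}\\
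\big|dH(z)|_T\big|=o(|dH(z)|)\qquad\text{as }z\to z^0,\ z\notin X.\label{gen2}
\end{gather}
Fix such a point and a complex complement $T'$ of $T$ in $\C^n$. For small nonzero $y\in T'$ we have $z^0+y\notin X$. By \eqref{gen2}, the holomorphic map
\[
A(y):=dH(z^0+y)|_{T'}\in(T')^*
\]
has an isolated zero at $y=0$, and $dH(z^0+y)|_T=o(|A(y)|)$. An isolated zero of a holomorphic map between spaces of equal dimension has positive Brouwer degree.

\smallskip
\emph{Step 3: the degree.} Split $\Theta^\eps$ into its parts in $(T')^*$ and in $T^*\times\R$. By \eqref{adjoint}, the derivative in $\gamma$ of the second part of $\Theta^0$ at $(z^0,\gamma^*)$ is
\[
B\colon\R^N\to T^*\times\R,\qquad B\eta=\Big(\sum_j\eta_j\xi_j(z^0,\cdot),\ \eta\cdot\nu\Big).
\]
A real linear functional on $T^*\times\R$ has the form $(\beta,s)\mapsto\Re\beta(v)+ts$, with $v\in T$ and $t\in\R$. If it vanishes on the range of $B$, then $\Re\xi(z^0,v)+t\nu=0$. By \eqref{gen1} this forces $v=0$, and then $t=0$. So $B$ is onto, and it restricts to an isomorphism on some subspace $S\subset\R^N$.

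As $(y,\eta)\to0$ in $T'\times S$, we have
\[
\Theta^0(z^0+y,\gamma^*+\eta)=\big(A(y),B\eta\big)+\big(O(|\eta|),\ o(|A(y)|+|\eta|)\big).
\]
Consider a small zero of the linear homotopy between this map and $(A(y),B\eta)$. The first component gives $|A(y)|\le C|\eta|$, and the second then gives $|\eta|=o(|\eta|)$. Hence $\eta=0$ and $y=0$. Therefore $\Theta^0$ has degree $\pm\deg A\ne0$ on every small ball centered at the origin of $T'\times S$. Each such ball contains a zero of $\Theta^\eps$ once $\eps>0$ is small enough, and Step 1 completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $\Omega=0$. The set $\mathcal Z$ is semianalytic near $(0,\lambda^*)$. By Proposition~\ref{prop:closure} and \ref{curve}, there is an analytic curve $(\eps(t),\lambda(t))$ which starts at $(0,\lambda^*)$ and lies in $\mathcal Z$ for $t>0$. After an analytic change of parameter, $\eps=t^p$ for some $p\ge1$. Taking $f=f(\eps,\lambda)$, we obtain (i) from Proposition~\ref{prop:red}(i), and (ii) from \eqref{fexp}.

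Suppose now that $\lambda^*$ is rotating and collinear. By \eqref{P}, each $z_j^*$ is a real combination of the differences $z_j^*-z_k^*$. After a rotation we may therefore assume that $z^*\in\R^N$. For real $z$, replacing each $f_j(w)$ by $\overline{f_j(\overline w)}$ changes $\cG_j(w)$ into $-\cG_j(\overline w)$. By local uniqueness the domains $\cO_j$ are symmetric about the real axis, and so $P^\eps$ is real. The analytic implicit function theorem gives the result, with $p=1$, provided that $DP(\lambda^*)\colon\R^N\times\R^N\to\R^N$ is onto.

Suppose that $\sum\gamma_jv_j\,dP_j$ vanishes on real variations, for some $v\in\R^N$. Take $W(x)=\sum\gamma_k/(x-z_k)-2\Omega x$. Then $W_{j,0}=0$, formula \eqref{adjoint} holds for real variations, and \eqref{local} is unchanged. Hence $\Phi W'-W\Phi'$ has no poles. It vanishes at infinity, and so it is zero. Thus $\Phi/W$ is constant. Letting $x\to\infty$ gives $\Phi=0$, and so $v=0$.
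\end{proof}

\section{Examples of degenerate vortex equilibria}\label{sec:examples}

\noindent\textbf{Seven stationary vortices.}
Place a vortex $\gamma_0$ at the origin and vortices $\gamma_s$ at $\pm z_s$, $s=1,2,3$. The equation at the origin holds by symmetry, and
\[
z_sP_s=\gamma_0+\frac{\gamma_s}2+\sum_{r\in\{1,2,3\}\setminus\{s\}}\frac{2\gamma_rz_s^2}{z_s^2-z_r^2}.
\]
These three expressions vanish for \eqref{seven}, where $(z_s^2)=(1,15,-6)$ and $(\gamma_s)=(-38,58,22)$. Let $v$ equal $0$ at the origin and $\pm t_sz_s$ at $\pm z_s$, with $(t_s)=(0,88,145)$. The equation $D_zP\,v=0$ reads
\[
\sum_{r\ne s}\frac{\gamma_rz_r^2(t_s-t_r)}{(z_s^2-z_r^2)^2}=0,\qquad s=1,2,3,
\]
and is checked by substitution. Since the $z_s^2$ are real, so is $\xi(z,v)$. By \eqref{adjoint}, $\Im\sum\gamma_jv_j\,dP_j=0$. As $v$ is not of the form $az+b\one$, this relation is independent of the three given by \eqref{ident}. The Jacobian in $(z,\gamma)$ therefore has rank at most $2N-4$.

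\medskip
\noindent\textbf{Two rotating squares.}
Place vortices $\gamma_1$ at $i^kz_1$ and $\gamma_2$ at $i^kz_2$, where $z_1>0$ and $z_2=\sqrt s\,e^{i\pi/4}z_1$. Then
\[
z_1P_1=\frac32\gamma_1+\frac{4\gamma_2}{1+s^2}-2\Omega z_1^2,\qquad
z_2P_2=\frac32\gamma_2+\frac{4\gamma_1s^2}{1+s^2}-2\Omega sz_1^2,
\]
and both vanish for \eqref{squares}. The combination
\[
sz_1P_1-z_2P_2=(s\gamma_1-\gamma_2)\Big(\frac32-\frac{4s}{1+s^2}\Big)
\]
vanishes there to second order. Consider the form $s\sum\Re(z_j\,dP_j)-\sum\Re(z_j\,dP_j)$, the sums being taken over the first and the second square respectively. It vanishes on the variations of $(z,\gamma,\Omega)$ which preserve the dihedral symmetry. It is invariant under that symmetry, and so by averaging it vanishes on all variations. This relation is independent of $\Im\sum\gamma_jz_j\,dP_j=0$, so the rank is at most $2N-2$.

\section{Rotating equilibria and nested polygons}\label{sec:rot}

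\subsection{A stationary cluster with adjustable moments}
Nested polygons are classical equilibria; see \cite{Aref,HW}. We need a particular stationary family, and its linearization under perturbations without symmetry.

Let $m=2N+1$ and $K>m$. Put $t_1=0$ and define $t_2<0$ by $m\coth\frac m2(t_1-t_2)=K$. Write $K_1=K$, $K_2=-K$ and $\Delta=K^2-m^2$. The \emph{model cluster} consists of a vortex of strength $G_0$ at the origin and of vortices of strength $G_s$ at the points $e^{t_s+2\pi ik/m}$, for $s=1,2$ and $0\le k<m$, where
\begin{equation}\label{model}
G_0:=\tfrac12(K^2+1)-m>0,\qquad G_s:=1+K_s .
\end{equation}
For an arbitrary $(y,g)\in\mathcal C_{2m+1}$, set
\[
Q_j:=\sum_{k\ne j}\frac{g_k}{y_j-y_k},\qquad \mu_l:=\sum_kg_ky_k^l,
\]
and let $\mathcal Y(y,g)$ be the space of $c\in\C^{2m+1}$ with $\sum g_jc_j=0$ and $\Im\sum g_jy_jc_j=0$. It has real codimension $3$.

\begin{lemma}\label{lem:cluster}
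At the model cluster we have $Q=0$ and $\mu_1=\dots=\mu_N=0$, and the range of the differential of $(Q,\mu_2,\dots,\mu_N)$ is $\mathcal Y\times\C^{N-1}$.
\end{lemma}

\begin{proof}
\emph{Step 1: equilibrium.} The moments, and the component of $Q$ at the origin, vanish by symmetry. Let $W=\sum g_k/(x-y_k)$ and $x=e^t$. Then
\[
xW=\frac{K^2+1}2+\frac m2\sum_{s=1}^2G_s\coth\frac m2(t-t_s).
\]
With $\tau=t-t_s$ and $s'=3-s$, this gives
\begin{equation}\label{Wexp}
e^{t_s}W=\frac{G_s}\tau-\frac{G_s}2+\Big(\frac{G_sm^2}{12}-\frac{G_{s'}\Delta}4\Big)\tau+O(\tau^2),
\qquad\text{while}\qquad
\frac{e^{t_s}}{x-e^{t_s}}=\frac1\tau-\frac12+\frac\tau{12}+O(\tau^2).
\end{equation}
So the constant Laurent coefficient of $W$ vanishes at every vortex, that is, $Q=0$.

\smallskip
\emph{Step 2: the cokernel.} By \eqref{ident}, the range lies in $\mathcal Y\times\C^{N-1}$. It remains to show that the relations
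\[
\Re\Big(\sum_ja_j\,dQ_j+\sum_{l=2}^Np_l\,d\mu_l\Big)=0,\qquad a_j,p_l\in\C,
\]
form a space of real dimension at most $3$. Put $\Phi=\sum a_j/(x-y_j)-\sum p_lx^l$. As in \eqref{adjoint}, the relation holds if and only if, at every vortex,
\begin{equation}\label{coker}
\text{(a)}\quad a_jW_{j,1}=g_j\Phi_{j,1},\qquad\qquad\text{(b)}\quad\Re\Phi_{j,0}=0 .
\end{equation}
All complex multiples of $W$ satisfy \eqref{coker}. Subtracting one of them, we may assume that $\Phi$ is regular at the origin. We must show that at most one real dimension is left.

Write $\Phi=\sum_{l=0}^{m-1}\Phi^l$, where $\Phi^l(e^{2\pi i/m}x)=e^{2\pi il/m}\Phi^l(x)$. Condition (a) says that $W\Phi'$ has no residues. It is complex linear and invariant under these rotations, so each $\Phi^l$ satisfies it. Fix $l$, put $\kappa=2l-m$, and set $p_l=0$ if $l\notin[2,N]$. There are constants $B_1,B_2$ such that
\[
\Phi^l=\sum_{s=1}^2B_sE(t-t_s)-p_lx^l,\qquad
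E(\tau):=\frac{me^{l\tau}}{e^{m\tau}-1}=\frac1\tau+\frac\kappa2+\Big(\frac{\kappa^2}8-\frac{m^2}{24}\Big)\tau+O(\tau^2).
\]
The numbers $E_s:=E(t_s-t_{s'})$ satisfy $E_1E_2=-\Delta/4$ and $E'(t_s-t_{s'})=\frac12(\kappa-K_s)E_s$. By \eqref{Wexp}, the constant Laurent coefficient of $\Phi^l$ at $e^{t_s}$ is
\begin{equation}\label{const}
\tfrac12(\kappa+1)B_s+E_sB_{s'}-p_le^{lt_s}.
\end{equation}
Also by \eqref{Wexp}, condition (a) at $e^{t_s}$ says that the coefficients of $(\tau^{-1},\tau)$ in $\Phi^l$ are proportional to those in $W$. With $h:=2l(m-l)=\frac12(m^2-\kappa^2)$, this reads
\begin{equation}\label{system}
(G_{s'}\Delta-G_sh)B_s+2G_s(\kappa-K_s)E_sB_{s'}=4lG_sp_le^{lt_s},\qquad s=1,2.
\end{equation}

\smallskip
\emph{Step 3: the modes.} The system \eqref{system} for $(B_1,B_2)$ has determinant
\[
G_1G_2h^2-h\Delta(G_1+G_2)^2 .
\]
Since $G_1G_2<0$ and $\Delta>0$, this is negative for $l\ne0$. Hence $\Phi^l=0$ for $l=1$ and for $N<l<m$.

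Let $2\le l\le N$. On each polygon, the discrete Fourier transform of (b) shows that the constant Laurent coefficient of $\Phi^l$ is minus the conjugate of that of $\Phi^{m-l}$. As $m-l>N$, the expression \eqref{const} vanishes. Using this to eliminate $p_l$ from \eqref{system}, we obtain
\[
(G_{s'}\Delta-G_s\tilde h)B_s-2G_s(m+K_s)E_sB_{s'}=0,\qquad \tilde h:=2l(l+1).
\]
The determinant is now $G_1G_2\tilde h^2-\tilde h\Delta(G_1^2+G_2^2)<0$. So $B_1=B_2=0$, and then $p_l=0$.

Thus $\Phi=\Phi^0$. For $l=0$ the matrix of \eqref{system} is nonzero, so its kernel has complex dimension at most one. The function $xW-\mu_0=\sum g_jy_j/(x-y_j)$ satisfies (a) by \eqref{trivial}, and so $\Phi$ is a multiple of it. Its value at the origin is $-2m$, so (b) forces the multiple to be imaginary.
\end{proof}

\subsection{Removing the degeneracy}
We shall twice use the following form of the implicit function theorem. Let $F(K,\delta,x)$ be smooth, with $K$ in an interval and with $x$ and $F$ finite-dimensional. Suppose that $F(K,0,x_0(K))=0$ along a smooth curve $x_0$, and that $D_xF$ is onto there. Then $F=0$ has a smooth solution $x(K,\delta)$ on a neighborhood of $\{\delta=0\}$, with $x(K,0)=x_0(K)$. Indeed, if we require $x-x_0(K)$ to be orthogonal to $\ker D_xF(K,0,x_0(K))$, the local solutions are unique and so fit together.

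\begin{proposition}\label{prop:dense}
Let $\lambda^*\in\mathcal C_N$ be a rotating solution of \eqref{P}. There is a smooth curve $\lambda^K\in\mathcal C_{N'}$, $K>m$, of solutions with the same $\Omega$, such that $D_\lambda P(\lambda^K)$ has rank $2N'-1$ and \eqref{limit} holds as $K\to\infty$.
\end{proposition}

\begin{proof}
Multiply the strengths \eqref{model} by a common real factor so that $\mu_0=\gamma_1^*$. This does not affect Lemma~\ref{lem:cluster}. As $K\to\infty$, the central strength tends to $\gamma_1^*$, the other strengths tend to $0$, and the positions stay in the closed unit disc.

Let $\mathcal M$ be the manifold of clusters $(y,g)$ with $\mu_0=\gamma_1^*$ and $\mu_1=0$. The positions and strengths of the $2m$ satellites are coordinates on it. At the model, translating $y$ and rescaling $g$ give three directions which are complementary to $T\mathcal M$ and lie in the kernel of the differential in Lemma~\ref{lem:cluster}. So that differential has the same range when restricted to $T\mathcal M$.

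Replace the first vortex of $\lambda^*$ by vortices of strengths $g_j$ at $z_1^*+\delta y_j$, with $(y,g)\in\mathcal M$ and $\delta>0$ small. There are now $N+2m=N'$ vortices. Since $\lambda^*$ solves \eqref{P}, the equations at the unchanged vortices become
\[
P_k=\sum_j\frac{g_j}{z_k^*-z_1^*-\delta y_j}-\frac{\gamma_1^*}{z_k^*-z_1^*}=\sum_{l\ge2}\frac{\delta^l\mu_l}{(z_k^*-z_1^*)^{l+1}}=0,\qquad 2\le k\le N.
\]
The Vandermonde matrix $\big((z_k^*-z_1^*)^{-l-1}\big)_{2\le k,l\le N}$ is invertible. Applying its inverse and dividing the $l$-th equation by $\delta^l$, we get the equivalent system
\begin{equation}\label{outer}
\mu_l+\delta R_l(\delta,y,g)=0,\qquad 2\le l\le N,
\end{equation}
where the $R_l$ are smooth near $\delta=0$. Let $P^{\rm in}\in\C^{2m+1}$ collect the components of $P$ at the vortices of the cluster. Then $\delta P^{\rm in}$ is smooth near $\delta=0$, where it equals $Q$. With $\Pi_K$ the orthogonal projection onto the space $\mathcal Y$ of the model, we impose
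\begin{equation}\label{inner}
\Pi_K(\delta P^{\rm in})=0 .
\end{equation}
At $\delta=0$ the model solves \eqref{outer}--\eqref{inner}, and the differential on $T\mathcal M$ is onto. We therefore obtain solutions depending smoothly on $(K,\delta)$, at which the differential is still onto.

The sum $\sum\gamma_jz_j$ vanishes for $\lambda^*$ by \eqref{ident}, and it is unchanged by the replacement. So \eqref{ident} and \eqref{outer} show that $P^{\rm in}\in\mathcal Y(y,g)$. Near the model, $\Pi_K$ is injective on this space. Hence $P^{\rm in}=0$, and we have a solution of \eqref{P}.

The restriction of $DP$ to $T\mathcal M$ has rank at least $\dim\mathcal Y+2(N-1)=2N'-3$, and $\sum\gamma_j\,dP_j=0$ on $T\mathcal M$. On the other hand, by \eqref{ident}, moving a single vortex $z_k$ gives $\sum\gamma_j\,dP_j=-2\Omega\gamma_k\,d\overline{z_k}$, which takes every complex value. So the full rank is at least $2N'-1$, the largest possible. Finally, we give the central vortex the label $1$ and take $\delta=\delta(K)>0$ smooth and decaying fast enough as $K\to\infty$.
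\end{proof}

\subsection{Existence of rotating vortex patch equilibria}
\begin{proof}[Proof of Theorem~\ref{thm:rot}]
Let $\lambda^K=(z^K,\gamma^K)$ be given by Proposition~\ref{prop:dense}. By \eqref{ident}, the range of $D_\lambda P(\lambda^K)$ is the real hyperplane
\[
\Big\{c\in\C^{N'}:\ \Im\sum_j\gamma_j^Kz_j^Kc_j=0\Big\}.
\]
The implicit function theorem gives a smooth $\lambda(K,\eps)$, with $\lambda(K,0)=\lambda^K$, for which $P^\eps(\lambda(K,\eps))$ is orthogonal to this hyperplane. For small $\eps$, locally uniformly in $K$, we then have
\[
\Big|\Im\sum_j\gamma_jz_jP_j^\eps\Big|\ge c_K|P^\eps|,\qquad c_K>0.
\]
Comparing with Proposition~\ref{prop:red}(iii) yields $P^\eps=0$. By Proposition~\ref{prop:red}(i), we have a vortex patch equilibrium.

Choose a smooth function $\eps(K)>0$ on $[m+1,\infty)$, with negative derivative and limit zero. We take it so small that the above applies and
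\[
|\lambda(K,\eps(K))-\lambda^K|+\max_j\|f_j\|_{\mathcal V}\le1/K .
\]
Then \eqref{limit} holds, and the patches are strictly convex for large $K$. Using $\eps$ as the parameter completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aref} H.~Aref, P.~K. Newton, M.~A. Stremler, T.~Tokieda and D.~L. Vainchtein, \emph{Vortex crystals}, Adv. Appl. Mech. 39 (2003).
\bibitem{CLW} D.~Cao, Z.~Liu and J.~Wei, \emph{Regularization of point vortices for the Euler equation in dimension two, part II}, arXiv:1208.5540.
\bibitem{CWW} R.~M. Chen, S.~Walsh and M.~H. Wheeler, \emph{Desingularization and global continuation for hollow vortices}, arXiv:2303.03570.
\bibitem{Cl} P.~A. Clarkson, \emph{Vortices and polynomials}, Stud. Appl. Math. 123 (2009).
\bibitem{Cuba} E.~Cuba, \emph{Existence of vortex patch equilibria for active scalar equations}, arXiv:2412.00236.
\bibitem{DRY} J.~Draisma, J.~Rau and C.~H. Yuen, \emph{The dimension of an amoeba}, Bull. Lond. Math. Soc. 52 (2020).
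\bibitem{GH} C.~Garc\'ia and S.~V. Haziot, \emph{Global bifurcation for corotating and counter-rotating vortex pairs}, Comm. Math. Phys. 402 (2023).
\bibitem{HL} H.~A. Hamm and L\^e D.~T., \emph{Un th\'eor\`eme de Zariski du type de Lefschetz}, Ann. Sci. \'Ecole Norm. Sup. (4) 6 (1973).
\bibitem{HH} Z.~Hassainia and T.~Hmidi, \emph{Steady asymmetric vortex pairs for Euler equations}, Discrete Contin. Dyn. Syst. 41 (2021).
\bibitem{HW} Z.~Hassainia and M.~H. Wheeler, \emph{Multipole vortex patch equilibria for active scalar equations}, SIAM J. Math. Anal. 54 (2022); arXiv:2103.06839.
\bibitem{Hir} H.~Hironaka, \emph{Stratification and flatness}, in Real and Complex Singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.
\bibitem{HM} T.~Hmidi and J.~Mateu, \emph{Existence of corotating and counter-rotating vortex pairs for active scalar equations}, Comm. Math. Phys. 350 (2017).
\bibitem{Loj} S.~\L ojasiewicz, \emph{Ensembles semi-analytiques}, lecture notes, IH\'ES, 1965.
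\bibitem{LWZ} Y.~Long, Y.~Wang and C.~Zeng, \emph{Concentrated steady vorticities of the Euler equation on 2-d domains and their linear stability}, J. Differential Equations 266 (2019).
\bibitem{NS} M.~Nisse and F.~Sottile, \emph{Describing amoebas}, arXiv:1805.00273.
\bibitem{ON} K.~A. O'Neil, \emph{Stationary configurations of point vortices}, Trans. Amer. Math. Soc. 302 (1987).
\bibitem{T} B.~Turkington, \emph{Corotating steady vortex flows with $N$-fold symmetry}, Nonlinear Anal. 9 (1985).
\bibitem{Wan} Y.-H. Wan, \emph{Desingularizations of systems of point vortices}, Phys. D 32 (1988).
\bibitem{Xue} J.~Xue, \emph{Generic finiteness of rotating relative equilibria in the planar $N$-vortex problem}, arXiv:2611.19478.
\bibitem{Zak} F.~L. Zak, \emph{Tangents and Secants of Algebraic Varieties}, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.
\end{thebibliography}

\end{document}
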